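\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Relaxation time and fluctuations of the KPZ equation\\ on large circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the KPZ equation on a circle of length $L$, driven by space-time white noise. We prove that its mixing time in total variation is of order $L^{3/2}$, and that solutions driven by the same noise synchronize within a time of that order. In equilibrium, the variance of the height at time $t$ is of order $t^{2/3}+tL^{-1/2}$ for all large $t$ and $L$, and we obtain a limit law in each of the regimes $t\ll L^{3/2}$, $t\asymp L^{3/2}$ and $t\gg L^{3/2}$. The proofs rest on a Gaussian bound for the difference between the Green's functions of the stochastic heat equation on the circle and on $\R$. A space-time Gronwall argument gives this bound for bounded times, and an induction on dyadic time scales extends it to times of order $L^{3/2}$.
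\end{abstract}

\section{Introduction}\label{s1}

The subject of this article is the Kardar--Parisi--Zhang (KPZ) equation on the circle $\T_L=\R/L\Z$, when the length $L$ and the time $t$ are both large. Let $W_L$ be a space-time white noise on $\R_+\times\T_L$, which we also regard as an $L$-periodic noise on $\R_+\times\R$. For $h_0\in C(\T_L)$, the equation is
\begin{equation}\label{kpz}
\begin{cases}
\partial_t h=\frac12\partial_x^2h+\frac12(\partial_xh)^2+\dot W_L, & t>0,\ x\in\T_L,\\
h(0,x)=h_0(x), & x\in\T_L.
\end{cases}
\end{equation}
It is understood in the Cole--Hopf sense: $u=e^h$ is the random field solution of
\begin{equation}\label{she}
\partial_t u=\tfrac12\partial_x^2u+u\,\dot W_L .
\end{equation}
The law $\pi_L$ of the Brownian bridge on $[0,L]$ is invariant for the Markov process $h(t,\cdot)-h(t,0)$ \cite{BG,FQ}. We say that $h$ is \emph{in equilibrium} if $h_0$ has law $\pi_L$ and is independent of $W_L$.

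A basic prediction of KPZ scaling (see \cite{GS}) is that \eqref{kpz} relaxes in a time of order $L^{3/2}$, whereas the linear equation needs a time of order $L^2$. Well before that time, $h$ should fluctuate as on $\R$. Well after it, the fluctuations should be Gaussian. We prove these statements, together with the existence of a scaling limit at the crossover (Theorems \ref{t1}--\ref{t3}).

For fixed $L$, exponential ergodicity, synchronization and a central limit theorem are proved in \cite{GK,Ro}. The $L^2$-estimate of \cite{GP} gives a relaxation rate of the diffusive order $L^{-2}$. On $\R$, the equilibrium variance is of order $t^{2/3}$ \cite{BQS}, and the rescaled equation converges \cite{Wu} to the directed landscape of \cite{DOV}. The closest work on \eqref{kpz} is that of Dunlap, Gu and Komorowski \cite{DGK}. For $L=\lambda t^\alpha$, they show that the equilibrium variance is of order $tL^{-1/2}$ if $\alpha<2/3$, or if $\alpha=2/3$ and $\lambda$ is small. The other cases are left open there. To our knowledge, the order of the mixing time and the limit laws in the three regimes had not been established for \eqref{kpz}.

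More is known for discrete models. For the totally asymmetric exclusion process on a ring, the crossover distributions are computed in \cite{BL,BLL}, and the order of the mixing time is found by Schmid and Sly \cite{SS}. Aggarwal, Corwin and Schmid \cite{ACS} have recently constructed a periodic directed landscape by gluing copies of the landscape on $\R$.

Our starting point is the method of Candil, Dalang and Sanz-Sol\'e \cite{CDS}. They drive the stochastic heat equation on an interval and on $\R$ by the same noise, and use a space-time Gronwall lemma to show that the \emph{localization error} is at most of order $e^{-cL^2/t}$, for bounded $t$. For \eqref{she}, this argument by itself stops at times of order $L$, because moments grow exponentially in $t$ while typical values decay exponentially. We therefore use it only for times of order one. We then double the time repeatedly, using tail estimates on $\R$ to control each step. The result (Theorem \ref{t4}) is that the same rate $e^{-cL^2/t}$ holds for the \emph{relative} error up to times of order $L^{3/2}$, outside an event of small probability.

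Several other ideas are adapted from last passage percolation. These are the dyadic control of transversal displacements \cite{BSS}, the comparison with two stationary solutions \cite{CP}, the passage from coalescence to mixing \cite{SS}, and the replacement of one time slab at a time \cite{DZ}. The description of a periodic limit through local copies of the landscape on $\R$ is due to \cite{ACS}.

Section \ref{s2} treats bounded times. Section \ref{s3} lists the facts on $\R$ that we use and states the results. The relaxation time is studied in Section \ref{s4} and the fluctuations in Section \ref{s5}. Both sections rely on Theorem \ref{t4}, which is proved in Section \ref{s6}, independently of them. An appendix contains two estimates on $\R$ and a Gronwall-type lemma. Throughout, $c$ and $C$ are positive constants that do not depend on $t$ or $L$, and $\|\cdot\|_p$ is the $L^p(\Omega)$-norm.

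\section{The case of bounded times}\label{s2}

Let $L\ge1$ and $\Gamma_t(x)=(2\pi t)^{-1/2}e^{-x^2/(2t)}$. For an interval $I$ of length at most $L$, let $W^I$ be the noise that equals $W_L$ on $\R_+\times I$ and equals an independent white noise on $\R_+\times I^c$. Then $W^I$ is a white noise on $\R_+\times\R$. Different intervals are completed by independent noises.

We write $Z_L(s,x;t,y)$ for the solution at $(t,y)$ of \eqref{she} \emph{on $\R$}, started from $\delta_x$ at time $s$. We write $Z^I$ when $W_L$ is replaced by $W^I$, and $Z$ when it is replaced by a generic white noise on $\R_+\times\R$. As usual, these Green's functions are positive and continuous in $(x,y)$, and they are independent over non-overlapping time intervals. They have the semigroup property
\begin{equation}\label{CK}
Z_L(r,x;t,y)=\int_\R Z_L(r,x;s,z)\,Z_L(s,z;t,y)\,dz,\qquad r<s<t .
\end{equation}
Moreover, $Z_L$ is invariant under $(x,y)\mapsto(x+L,y+L)$. Set $U_L(t,x,y)=Z_L(0,x;t,y)/\Gamma_t(y-x)$ and define $U^I$ in the same way.

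\begin{prop}\label{p1}
Let $0<t\le4$ and let $K\subset\R^2$ be a unit square.

(a) For $p\ge1$ and $U\in\{U_L,U^I\}$, we have $\big\|\,\|U(t,\cdot,\cdot)-1\|_{C^{1/8}(K)}\big\|_p\le C_p\,t^{1/8}$.

(b) If $\dist(x,I^c)-|x-y|\ge\rho\ge0$ for all $(x,y)\in K$, then
\[
E\Big[\sup_{(x,y)\in K}|U_L(t,x,y)-U^I(t,x,y)|\Big]\le C\exp\Big(-\frac{\rho^2}{36t}\Big).
\]
\end{prop}

\begin{proof}
As in \cite{CKNP}, we divide the mild equation by the heat kernel. With $r=s(t-s)/t\le1$ and $m=x+\frac st(y-x)$, this gives
\begin{equation}\label{U}
U_L(t,x,y)=1+\int_0^t\!\int_\R\Gamma_r(z-m)\,U_L(s,x,z)\,W_L(ds,dz),
\end{equation}
and similarly for $U^I$. Let $k$ be deterministic and $g$ predictable. After periodizing the integrand, the Burkholder, Minkowski and Cauchy--Schwarz inequalities give, for $p\ge2$,
\begin{equation}\label{BDG}
\Big\|\int_0^t\!\int_\R kg\,dW_L\Big\|_p^2\le C_p\int_0^t ds\,\Big(\sup_z\sum_{j\in\Z}|k(s,z+jL)|\Big)\int_\R dz\,|k(s,z)|\,\|g(s,z)\|_p^2 .
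\end{equation}
The same bound holds for $W^I$. For $k=\Gamma_r(\cdot-m)$, the supremum is at most $Cr^{-1/2}$.

(a) Picard iteration and Lemma \ref{gron} show that $\|U\|_p\le C_p$. Hence $\|U-1\|_p^2\le C_p\int_0^tr^{-1/2}ds\le C_pt^{1/2}$. Fix $x,x'$ with $|x-x'|\le\eta$, and let $f(t)$ be the supremum of $\|U(t,x,y)-U(t,x',y')\|_p^2$ over $|y-y'|\le\eta$. For $|m-m'|\le\eta$, we have $\int|\Gamma_r(z-m)-\Gamma_r(z-m')|\,dz\le C\eta^{1/2}r^{-1/4}$. Therefore \eqref{BDG} yields
\[
f(t)\le C_p\,\eta^{1/2}t^{1/4}+C_p\int_0^tr^{-1/2}f(s)\,ds .
\]
By Lemma \ref{gron}, $f(t)\le C_p\eta^{1/2}t^{1/4}$. Kolmogorov's criterion gives (a).

(b) Fix $x$, and now let $f(t,y)=\|U_L(t,x,y)-U^I(t,x,y)\|_2^2$. Split the integrals in \eqref{U} according to whether $z\in I$, where the two noises agree. By \eqref{BDG},
\[
f(t,y)\le C\int_0^t ds\,r^{-1/2}\int_\R dz\,\Gamma_r(z-m)\,[f(s,z)+1_{I^c}(z)].
\]
This is a space-time Gronwall inequality of the kind used in \cite{CDS}. For $\lambda\ge0$, put
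\[
w(s,z)=\exp\big(\lambda|z-x|-\lambda\dist(x,I^c)+\lambda^2s/2\big)\ge1_{I^c}(z).
\]
Since $|m-x|\le|y-x|$ and $s+r\le t$, we have $\int\Gamma_r(z-m)w(s,z)\,dz\le2w(t,y)$. Lemma \ref{gron}, applied to $\sup_yf(t,y)/w(t,y)$, gives $f\le Cw$ with $C$ independent of $\lambda$. Taking $\lambda=\rho/t$, we get $f\le Ce^{-\rho^2/(2t)}$ on $K$. We conclude by (a), H\"older's inequality and the interpolation inequality $\sup_K|g|\le C\|g\|_{L^2(K)}^{1/9}\|g\|_{C^{1/8}(K)}^{8/9}$.
\end{proof}

\section{Notation, preliminaries and main results}\label{s3}

We center the logarithm of the Green's function by setting
\[
H(s,x;t,y)=\log Z(s,x;t,y)+\frac{t-s}{24},\qquad F(s,x;t,y)=H(s,x;t,y)+\frac{(x-y)^2}{2(t-s)} .
\]
The fields $H_L,F_L,H^I,F^I$ are defined from $Z_L$ and $Z^I$ in the same way. When the time interval is clear, we write $H(x,y)$ and $F(x,y)$. We use four known facts about the equation on $\R$, stated for the time interval $[0,t]$.
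\medskip

\noindent(F1) \emph{Symmetries and ordering} \cite{AJRS}. The law of the field $F$ is invariant under translations of $(x,y)$ in $\R^2$ and under the exchange of $x$ and $y$. Almost surely, for $x\le x'$ and $y\le y'$,
\[
H(x,y)+H(x',y')\ge H(x,y')+H(x',y).
\]

\noindent(F2) \emph{Tails.} For $t\ge2$ and $\lambda\ge0$,
\[
P\Big(\sup_{0\le y\le t^{2/3}}|F(0,y)|>\lambda t^{1/3}\Big)\le Ce^{-c\lambda}.
\]
This is a weak form of the one-point bounds of \cite{CG1,CG2}, combined with the bound on spatial increments in \cite{CGH}.
\medskip

\noindent(F3) \emph{Scaling limit} \cite{Wu}. As $T\to\infty$, the field $T^{-1/3}H(Ts,T^{2/3}x;Tt,T^{2/3}y)$ converges in law, locally uniformly, to a continuous field $\cL(s,x;t,y)$. Up to constant factors, $\cL$ is the directed landscape, and $2^{1/3}\cL(0,0;1,0)$ has the GUE Tracy--Widom law. In particular, $P(\cL(0,0;1,0)>\lambda)\ge\exp(-C\lambda^{3/2})$ for $\lambda\ge1$.
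\medskip

\noindent(F4) \emph{A jointly invariant pair} \cite{GRSS}. Let $\theta>0$. Let $f_-$ and $f$ be two-sided standard Brownian motions with drifts $-\theta$ and $\theta$, independent of each other and of the noise. Set
\[
f_+(y)=f_-(y)+\log\int_{-\infty}^ye^{f-f_-}-\log\int_{-\infty}^0e^{f-f_-},\qquad g_\pm(y)=\log\int_\R e^{f_\pm(x)+H(x,y)}dx .
\]
Then $f_+$ is a two-sided standard Brownian motion with drift $\theta$, and $(g_--g_-(0),\,g_+-g_+(0))$ has the same law as $(f_-,f_+)$.
\medskip

We measure relaxation by
\[
V_L(t)=\sup_{h_0}\big\|\mathrm{Law}\big(h(t,\cdot)-h(t,0)\big)-\pi_L\big\|_{TV},\qquad S_L(t)=\sup_{h_0,h_0'}\osc\big(h(t,\cdot)-h'(t,\cdot)\big).
\]
Here $\osc=\max-\min$, and $h,h'$ solve \eqref{kpz} with the same noise and initial conditions $h_0,h_0'$.

\begin{thm}\label{t1}
(a) There are constants $L_0,c,C$ such that for all $L\ge L_0$ and $t>0$,
\[
V_L(t)+E[1\wedge S_L(t)]\le C\exp\big(-c\,t/L^{3/2}\big).
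\]

(b) We have $\lim_{\delta\downarrow0}\liminf_{L\to\infty}V_L(\delta L^{3/2})=1$.

In particular, for each $\eps\in(0,1)$, the mixing time $\inf\{t:V_L(t)\le\eps\}$ is of order $L^{3/2}$.
\end{thm}

The next result concerns the rescaled Green's function
\[
\cH_T(s,x;t,y)=T^{-1/3}H_L(Ts,T^{2/3}x;Tt,T^{2/3}y).
\]
Convergence in law is meant locally uniformly in $(x,y)$, jointly for all rational $0\le s<t$.

\begin{thm}\label{t2}
Let $T\to\infty$ and $L/T^{2/3}\to\ell\in(0,\infty]$. Then $\cH_T$ converges in law to a field $\cL_\ell$, and $\cL_\infty=\cL$. For $\ell<\infty$, the law of $\cL_\ell$ is the only law of a field $\cM$ with the following properties.
\begin{itemize}
\item[(P1)] $\cM$ is continuous in $(x,y)$, invariant under $(x,y)\mapsto(x+\ell,y+\ell)$, and independent over non-overlapping time intervals. For $r<s<t$,
\[
\cM(r,x;t,y)=\max_z\,[\cM(r,x;s,z)+\cM(s,z;t,y)].
\]
\item[(P2)] Let $J$ be a compact interval and $0<d<(\ell-|J|)/32$. Uniformly over time intervals of length $\delta$, the following two quantities are $O(\delta^p)$ for every $p$, as $\delta\downarrow0$:

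-- the total variation distance between the laws of the restrictions of $\cM$ and $\cL$ to the set $\{x\in J,\ |x-y|\le d\}$;

-- the probability that $\cM(x,y)>-(x-y)^2/(4\delta)$ for some $x,y$ with $|x-y|\ge d$.
\end{itemize}
\end{thm}

\begin{thm}\label{t3}
Suppose that $h$ is in equilibrium. There are constants $L_0,c,C$ such that the following holds.

(a) For all $t,L\ge L_0$,
\[
c\,\big(t^{2/3}+tL^{-1/2}\big)\le\Var h(t,0)\le C\,\big(t^{2/3}+tL^{-1/2}\big).
\]

(b) If $t\to\infty$ and $L/t^{2/3}\to\ell\in(0,\infty]$, then $t^{-1/3}(h(t,0)+t/24)$ converges in law, and with all its moments, to
\[
\chi_\ell=\max_x\,[B_\ell(x)+\cL_\ell(0,x;1,0)].
\]
Here $B_\ell$ is independent of $\cL_\ell$. It is the periodic extension of a Brownian bridge on $[0,\ell]$ if $\ell<\infty$, and a two-sided Brownian motion if $\ell=\infty$.

(c) If $L\ge L_0$ and $t/L^{3/2}\to\infty$, then $(h(t,0)-E\,h(t,0))/\sqrt{\Var h(t,0)}$ converges in law to $N(0,1)$. This also holds for arbitrary deterministic initial conditions.
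\end{thm}

\begin{remark}
Up to a constant factor, $\chi_\infty$ has the Baik--Rains law. For $\ell<\infty$, we expect $\cL_\ell$ to be the periodic directed landscape of \cite{ACS}, up to normalization. This amounts to checking (P1) and (P2) for that object. We neither prove nor use this identification.
\end{remark}

All three theorems follow from the next bound on the localization error.

\begin{thm}\label{t4}
Let $t\ge2$ and $0<d\le L/32$, and let $I$ be an interval of length at most $L$. Put $D=d^2/t$ and $Q=(x-y)^2/t$. Outside an event of probability at most
\begin{equation}\label{fail}
C\,\frac Ld\,\exp\Big(-c\,\frac{d^2}{t^{4/3}}\Big),
\end{equation}
the following statements hold on the time interval $[0,t]$.

(a) $F_L(x,y)\le\max(D,Q)/100$ for all $x,y\in\R$, and $F_L(x,y)\ge-D/100$ whenever $|x-y|\le d$.

(b) $|H_L(x,y)-H^I(x,y)|\le e^{-D/200}$ whenever $|x-y|\le d$ and $\dist(x,I^c)\ge8d$.
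\end{thm}

We record some consequences of (a). Since $H_L=F_L-Q/2$,
\begin{equation}\label{c1}
H_L\le\tfrac{D}{100}-\tfrac Q4\ \text{ everywhere},\qquad H_L\le-\tfrac{2Q}5\ \text{ if }|x-y|\ge\tfrac d3,\qquad H_L\ge-D\ \text{ if }|x-y|\le d .
\end{equation}
Integrating in either $x$ or $y$, we get for $d\ge1$
\begin{equation}\label{c2}
\int_{|x-y|\ge d/3}e^{H_L}\le6\sqrt t\,e^{-D/30},\qquad\int_{|x-y|\le1}e^{H_L}\ge e^{-D/100}.
\end{equation}

\section{Proof of Theorem \ref{t1}}\label{s4}

Let $\bar h(t,y)=h(t,y)+t/24$ and $G(s,x;t,y)=\sum_{j\in\Z}\exp H_L(s,x+jL;t,y)$. Then
\begin{equation}\label{rep}
e^{\bar h(t,y)}=\int_\R e^{\bar h(s,x)+H_L(s,x;t,y)}\,dx=\int_{\T_L}e^{\bar h(s,x)}\,G(s,x;t,y)\,dx .
\end{equation}
Put $M(s,t)=\sup_{x,y}|\log G(s,x;t,y)|$. By \eqref{rep}, every solution satisfies $\osc h(t,\cdot)\le2M(s,t)$. Let $\Xi(s,t)$ be the smallest nonnegative number such that
\[
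H_L\le\Xi-\frac{(x-y)^2}{4(t-s)}\ \text{ for all }x,y,\qquad H_L\ge-\Xi\ \text{ for }|x-y|\le L .
\]
We first bound the moments of these variables.

\begin{lemma}\label{mom}
Let $A,p\ge1$. For $L\ge64$ and $128\le t\le AL^{3/2}$,
\[
\|\Xi(0,t)\|_p+\|M(0,t)\|_p\le C(A,p)\,L^2/t .
\]
\end{lemma}

\begin{proof}
Constants may depend on $A$. Since $M\le\Xi+C$, it suffices to find $C_0$ such that $P_n=P(\Xi>C_0n^2L^2/t)$ decays faster than every power of $n$, uniformly in $t$ and $L$.

Divide $[0,t]$ into $n\ge64$ intervals of length $\tau=t/n$. Suppose that on each of them
\begin{equation}\label{slab}
e^{H_L}\le e^{CL^2/\tau}\,\Gamma_{2\tau}(x-y)\ \text{ for all }x,y,\qquad H_L\ge-CL^2/\tau\ \text{ for }|x-y|\le L/32 .
\end{equation}
Then $\Xi\le C_0n^2L^2/t$ by \eqref{CK}. For the lower bound, one restricts the intermediate points to unit intervals centered on the straight line from $x$ to $y$.

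If $n\le t/2$, we apply Theorem \ref{t4} with $d=L/32$ on each interval. Since $\log\tau\le CL^2/\tau$, \eqref{c1} implies \eqref{slab}. Thus
\[
P_n\le Cn\exp\big(-cL^2(n/t)^{4/3}\big)\le Cn\,e^{-cn^{4/3}}.
\]
If $t/2<n\le L^4$, then $P_n\le P_{\lfloor t/2\rfloor}\le Cte^{-cL^2}\le Ce^{-c\sqrt n}$.

If $n>L^4$, then $\tau\le An^{-5/8}$, and we may assume that $\tau\le2$. By Proposition \ref{p1}(a), periodicity and a union bound over unit squares, $|U_L-1|\le\frac12\max(1,|x-y|/L)$ everywhere, except with probability $C_qL^2\tau^{q/8}$. Here $q\ge2$ is arbitrary. This bound implies \eqref{slab}, so $P_n\le C_q\,n^{3/2-5q/64}$.
\end{proof}

By Lemma \ref{mom}, we can fix $B$ such that
\begin{equation}\label{B}
P\big(M(0,t)\le B\sqrt L\big)\ge0.9\qquad\text{for }L\ge64,\ L^{3/2}\le t\le6L^{3/2}.
\end{equation}
The next lemma shows that, with a probability that does not vanish as $L\to\infty$, the noise strongly favors a prescribed small arc.

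\begin{lemma}\label{corr}
Let $a\in(0,1/4]$ and $b\ge1$. There are $\delta\in(0,1]$ and $c>0$ such that, for large $L$, the following holds on the time interval $[0,\delta L^{3/2}]$ with probability at least $c$:
\[
H_L\ge b\sqrt L\ \text{ on }[0,1]^2,\qquad\int_\R e^{H_L(x,y)}dy\le Le^{\sqrt L}\ \text{ for all }x\in[aL,L-aL].
\]
\end{lemma}

\begin{proof}
Let $\tau=\delta L^{3/2}$, so that $\sqrt L=\delta^{-1/3}\tau^{1/3}$. Put $d=aL/32$, $I=[-aL/2,aL/2]$ and $I'=[aL/2,L-aL/2]$. The noises $W^I$ and $W^{I'}$ are independent.

By (F3), for large $L$, the event $\{H^I\ge b\sqrt L+1\text{ on }[0,1]^2\}$ has probability at least $\exp(-C_b\delta^{-1/2})$. By Lemma \ref{box}, the event
\[
\{F^{I'}(x,y)\le\sqrt L-1\text{ for all }x\in I',\ |x-y|\le d\}
\]
fails with probability at most $C\delta^{-4/3}\exp(-c\delta^{-1/3})$. This is at most $1/2$ for small $\delta$.

These two events, together with the conclusions of Theorem \ref{t4} for $I$ and $I'$, imply the assertion. Indeed, they give $H_L\le\sqrt L-(x-y)^2/(4\tau)$ for $x\in[aL,L-aL]$ and all $y$. The probability in question is therefore at least
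\[
\tfrac12\exp(-C_b\delta^{-1/2})-C_a\exp(-c_a\delta^{-4/3}),
\]
which is positive for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
\emph{Step 1: synchronization with positive probability.} We show that for large $L$,
\begin{equation}\label{sync}
P\big(S_L(4L^{3/2})\le L^{-2}\big)\ge c_0>0 .
\end{equation}
We use times $0<t_1<t_2<t_3<t_4=4L^{3/2}$ and impose one event on each of the four intervals. The events are independent and do not depend on the initial conditions.

Let $t_1=L^{3/2}$ and require that $M(0,t_1)\le B\sqrt L$. Then $\osc h(t_1,\cdot)\le2B\sqrt L$.

Let $t_2=t_1+\tau$ with $\tau=\delta_1L^{3/2}$. Take $I=[-L/2,L/2]$ and $d=L/32$, so that $D=\sqrt L/(1024\,\delta_1)$. Fix $\delta_1\le1$ so small that \eqref{fail} is at most $0.1$ and $D\ge100(2B+1)\sqrt L$. By Lemmas \ref{mom} and \ref{cross}, there are $B_1$ and $a\le1/256$ such that the following hold on $[t_1,t_2]$ with probability at least $0.7$: the conclusions of Theorem \ref{t4}, the bound $2M(t_1,t_2)\le B_1\sqrt L$, and
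\begin{equation}\label{prod}
H^I(x,y)=H^I(x,0)+H^I(0,y)-H^I(0,0)+O(L^{-3}),\qquad|x|\le L,\ |y|\le aL .
\end{equation}
Let $|y|\le aL\le d/8$, and write $e^{\bar h(t_2,y)}$ as the first integral in \eqref{rep}, with $s=t_1$. By \eqref{c2}, the relative contribution of $|x|>d/2$ is at most
\[
6\sqrt\tau\,\exp\big(2B\sqrt L-D/30+D/100\big)=O(L^{-3}).
\]
For $|x|\le d/2$, we use Theorem \ref{t4}(b) and \eqref{prod}. We find that $\bar h(t_2,y)-H^I(0,y)$ is constant on $[-aL,aL]$, up to $O(L^{-3})$, uniformly in $h_0$. Given two solutions, add constants to them so that $\bar h(t_2,0)=\bar h'(t_2,0)=0$. At time $t_2$, we then have
\begin{equation}\label{loc}
|\bar h|,|\bar h'|\le B_1\sqrt L\ \text{ on }\T_L,\qquad|\bar h-\bar h'|\le CL^{-3}\ \text{ on }[-aL,aL].
\end{equation}

On $[t_2,t_3]$, require the event of Lemma \ref{corr} with $b=2B_1+2B+2$. This determines $t_3$. Finally, require that $M(t_3,t_4)\le B\sqrt L$. In the formula
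\[
e^{\bar h(t_4,y)}=\int_{\T_L^2}e^{\bar h(t_2,x)}\,G(t_2,x;t_3,z)\,G(t_3,z;t_4,y)\,dx\,dz ,
\]
the set $\{x\in[aL,L-aL]\}$ contributes at most $L^2e^{(B_1+B+1)\sqrt L}$. The square $[0,1]^2$ contributes at least $e^{(B_1+B+2)\sqrt L}$. Hence, up to a relative error $L^2e^{-\sqrt L}$, we may restrict $x$ to $[-aL,aL]$. The same is true for $h'$. By \eqref{loc}, $|\bar h-\bar h'|\le CL^{-3}$ on $\T_L$ at time $t_4$. This proves \eqref{sync}.

\emph{Step 2: the bound on $S_L$.} The quantity $\osc(h-h')$ is Hilbert's projective distance between $e^h$ and $e^{h'}$. A positive kernel does not increase this distance. By Birkhoff's theorem \cite{Bi}, a kernel whose range has diameter $\Delta$ contracts it by the factor $\tanh(\Delta/4)$. Among $n$ consecutive intervals of length $4L^{3/2}$, let $N$ be the number on which the event of Step 1 occurs. For $t\ge4nL^{3/2}$, we get $1\wedge S_L(t)\le2^{-N}$, and $E[2^{-N}]\le(1-c_0/2)^n$.

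\emph{Step 3: the bound on $V_L$.} Suppose that $|h_0-h_0'|\le\eta\le1$, and let $u=e^h$ and $u'=e^{h'}$. Then $e^{-\eta}u\le u'\le e^\eta u$ at all times. For $t\in[0,1]$, the field $v=(1-t)u+tu'$ solves
\[
\partial_tv=\tfrac12\partial_x^2v+v\,(\dot W_L+\beta),\qquad\beta=(u'-u)/v,\qquad|\beta|\le2\eta ,
\]
with $v(0)=u(0)$ and $v(1)=u'(1)$. By Girsanov's theorem, uniqueness for \eqref{she} and Pinsker's inequality, the laws of $u(1)$ and $u'(1)$ are within $\eta\sqrt L$ in total variation.

Let $\bar V(t)$ be the supremum of the total variation distance between the laws of $h(t,\cdot)-h(t,0)$ for two initial conditions. By \eqref{sync}, the last estimate and the Markov property,
\[
\bar V(4L^{3/2}+1)\le1-c_0+L^{-3/2}\le1-c_0/2 .
\]
Since $\bar V$ is submultiplicative and $V_L\le\bar V$, part (a) follows.

\emph{Step 4: proof of (b).} Let $t=\delta L^{3/2}$ and $d=L/32$. Choose $h_0\le0$, equal to $0$ on $[-1,1]$ and to $-L$ outside $[-2,2]+L\Z$. With probability at least $1-C\exp(-c\delta^{-4/3})$, \eqref{c1} and \eqref{c2} give
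\[
e^{\bar h(t,0)}\ge e^{-D/100},\qquad e^{\bar h(t,L/2)}\le6\sqrt t\,e^{-D/30}+Le^{-L+D/100}.
\]
For large $L$, this implies that $h(t,0)-h(t,L/2)\ge D/50=c\sqrt L/\delta$. Under $\pi_L$, this difference is $N(0,L/4)$. Letting $L\to\infty$ and then $\delta\downarrow0$ proves (b). The statement on the mixing time follows because $V_L$ is nonincreasing.
\end{proof}

\section{The three regimes of fluctuations}\label{s5}

We begin with the uniqueness statement in Theorem \ref{t2}. The idea is that, during a short time, the nearly optimal paths avoid some arc. Once this arc is removed, the circle cannot be distinguished from the line.

\begin{lemma}\label{uniq}
Two fields $\cM^0$ and $\cM^1$ that satisfy (P1) and (P2) have the same law.
\end{lemma}

\begin{proof}
Take the fields independent. Fix points $(s_a,x_a;t_a,y_a)$, $a=1,\dots,r$, with rational times. Divide $\R/\ell\Z$ into $N=9r+1$ equal arcs $A_1,\dots,A_N$, viewed as periodic subsets of $\R$. Let $A_j'$ be the open middle third of $A_j$. The complement of $A_j'$ is $J_j+\ell\Z$ for a compact interval $J_j$. We set $d=\ell/(100N)$, so that (P2) applies to each $J_j$.

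Call a time interval of length $\tau$ \emph{regular} for a field $\cM$ if, on that interval,
\[
\Big|\cM+\frac{(x-y)^2}{2\tau}\Big|\le\tau^{1/4}\ \text{ for }|x-y|\le d,\qquad\cM\le-\frac{(x-y)^2}{4\tau}\ \text{ for }|x-y|\ge d .
\]
By (P2) and Lemma \ref{box}, this fails with probability $O(\tau^p)$ for every $p$.

\emph{Restricting and perturbing the paths.} Let $\delta\downarrow0$ along rational values for which all the $s_a,t_a$ belong to $\delta\Z$. Let $\cM_k$ be the field on $[(k-1)\delta,k\delta]$. By (P1), $\cM(s_a,x_a;t_a,y_a)$ is the maximum of the weight $\sum_k\cM_k(\gamma_{k-1},\gamma_k)$ over paths $\gamma$ with the prescribed endpoints.

Put $m=\lfloor\delta^{-15/16}\rfloor$ and $\Delta=m\delta$. Call $\gamma$ \emph{admissible} if $|\gamma_i-\gamma_k|\le d$ whenever $|i-k|\le m$. With probability $1-o(1)$, all the relevant intervals of length at most $\Delta$ with endpoints in $\delta\Z$ are regular. In that case, a non-admissible path has weight at most $-d^2/(4\Delta)+C\Delta^{-3/4}$, which tends to $-\infty$.

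Let $\omega_{i,j}$ be independent uniform variables on $[0,1]$, independent of the fields. For each multiple $i$ of $m$, add $\delta^{1/8}\omega_{i,j}$ to the weight of a path if $\gamma_i\in A_j$. This changes each weight by $O(\delta^{1/16})$. Let $X_a$ be the supremum of the new weights over admissible paths. For each of the two fields, $X_a\to\cM(s_a,x_a;t_a,y_a)$ in probability.

\emph{Replacing one time interval.} We replace $\cM^0_k$ by $\cM^1_k$ for one $k$ at a time. There are $O(1/\delta)$ steps. It therefore suffices to show that each step changes the law of $X=(X_1,\dots,X_r)$ by $o(\delta)$ in total variation.

Fix $k$, and consider an index $a$ for which $X_a$ involves the $k$-th interval. Define $\bar X_a$ like $X_a$, but with $\cM_k(x,y)$ replaced by $-(x-y)^2/(2\delta)$. Define $\bar X_{a,j}$ in the same way, with the additional constraint $\gamma_{k-1}\in A_j'$. Say that $j$ is \emph{active} for $a$ if $\bar X_{a,j}\ge\bar X_a-3\delta^{1/4}$.

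There is a multiple $i$ of $m$ with $i\delta\in[s_a,t_a]$ and $|i-(k-1)|\le m$. An admissible path with $\gamma_{k-1}\in A_j'$ has $\gamma_i\in A_j$. Hence $\bar X_{a,j}-\delta^{1/8}\omega_{i,j}$ does not depend on $\omega_{i,1},\dots,\omega_{i,N}$. If ten indices are active for $a$, then the corresponding $\bar X_{a,j}$ are finite and within $3\delta^{1/4}$ of each other. This has probability at most $\binom N{10}(6\delta^{1/8})^9=o(\delta)$.

Since $N>9r$, with probability $1-o(\delta)$ there is a $j$ that is active for no $a$. The smallest such $j$ is a function of the variables other than $\cM_k$, and we condition on these variables. If the $k$-th interval is regular, then $X_a\ge\bar X_a-\delta^{1/4}$, while admissible paths with $\gamma_{k-1}\in A_j'$ have weight at most $\bar X_a-2\delta^{1/4}$. These paths can be discarded, so $X$ is determined by the restriction of $\cM_k$ to $\{x\in J_j,\ |x-y|\le d\}$. By (P2), the laws of this restriction for $\cM_k^0$ and $\cM_k^1$ are within $o(\delta)$ in total variation.
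\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
If $\ell=\infty$, we apply Theorem \ref{t4}(b) with $I=[-L/2,L/2]$ and $d=L/32$. The probability \eqref{fail} tends to $0$, and (F3) gives the result.

Let $\ell<\infty$. We first prove that $\cH_T(s,\cdot;t,\cdot)$ is tight on each square $[-R,R]^2$. By Lemma \ref{mom}, it is bounded above in probability. It is also bounded below in probability, by \eqref{CK} and the same lemma on a fixed number of subintervals.

For the modulus of continuity in $x$, we work in the original variables. Use \eqref{CK} at time $T(s+\delta)$, with intermediate point $z$, and apply Theorem \ref{t4} with $d=L/32$ on the first interval. There, $D\ge cT^{1/3}/\delta$. On the second interval, $T^{-1/3}\Xi$ is bounded in probability, uniformly in $\delta\le(t-s)/2$. By \eqref{c2} and the lower bound just obtained, the relative contribution of $|z-x|\ge d/3$ is at most $e^{-T^{1/3}}$. This holds on the whole square, with probability close to $1$ if $\delta$ is small and $T$ is large. On this event, for $|x-x'|\le d/3$,
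\[
|H_L(Ts,x;Tt,y)-H_L(Ts,x';Tt,y)|\le1+\sup_{|z-x|\le2d/3}|H_L(x,z)-H_L(x',z)|,
\]
where the right-hand side refers to the first interval. It is controlled by (F3) and by Theorem \ref{t4}(b), applied to finitely many intervals $I$. The variable $y$ is treated in the same way, by cutting at time $T(t-\delta)$. This proves tightness.

Let $\cM$ be a subsequential limit. Periodicity and independence pass to the limit. The composition rule follows from \eqref{CK} by Laplace's method, the tails being controlled by $\Xi$. To get (P2), apply Theorem \ref{t4} on a time interval of length $T\delta$, with $I=T^{2/3}(J+[-8d,8d])$ and with $T^{2/3}d$ in place of $d$. Take a joint subsequential limit of the rescaled fields $H_L$ and $H^I$. Outside an event of probability $C(\ell/d)\exp(-cd^2\delta^{-4/3})$, the limits agree on $\{x\in J,\ |x-y|\le d\}$ and $\cM$ satisfies the required upper bound, by \eqref{c1}. Lemma \ref{uniq} completes the proof.
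\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
\emph{Proof of (b).} Here $t\le AL^{3/2}$ for some $A$. On the time interval $[0,t]$, let
\[
\Upsilon=\sup_x\Big(H_L(x,0)+\frac{x^2}{4t}\Big)_++\sup_{|x|\le1}\big(H_L(x,0)\big)_- .
\]
Apply Theorem \ref{t4} with $I=[-L/2,L/2]$ and $d=L/32$. Outside the exceptional event, $\Upsilon$ exceeds the corresponding quantity for $H^I$ by at most $2$. By Lemma \ref{box}, that quantity is $O(t^{1/3})$ in every $L^p(\Omega)$. On the exceptional event, we use $\Upsilon\le2\Xi$. By Lemma \ref{mom} and H\"older's inequality, this event contributes at most $Ct^{1/3}\lambda e^{-c\lambda}$ to $\|\Upsilon\|_p$, where $\lambda=L^2/t^{4/3}$. Thus $\|\Upsilon\|_p\le Ct^{1/3}$.

On $[-L/2,L/2]$, we can write $h_0(x)=\beta(x)-\frac xL(\beta(L/2)-\beta(-L/2))$, with $\beta$ a two-sided Brownian motion. Hence $t^{-1/3}h_0(t^{2/3}\,\cdot)$ converges in law to $B_\ell$, and $\Upsilon'=\sup_x(|h_0(x)|-x^2/(8t))$ satisfies $\|\Upsilon'\|_p\le Ct^{1/3}$. By \eqref{rep},
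\[
|\bar h(t,0)|\le\Upsilon+\Upsilon'+C\log t ,
\]
and the integrand in \eqref{rep} is at most $\exp(\Upsilon+\Upsilon'-x^2/(8t))$. Theorem \ref{t2} and Laplace's method give the convergence in law. The moment bounds give the convergence of moments.

\emph{Proof of (a) for $t\le3L^{3/2}$.} We have $\chi_\ell\ge B_\ell(x)+\cL_\ell(0,x;1,0)$, and for a suitable $x$ the first term is an independent nondegenerate Gaussian variable. So $\chi_\ell$ is unbounded, and $0<\Var\chi_\ell<\infty$. By (b), every sequence with $t\to\infty$ and $t\le3L^{3/2}$ has a subsequence along which $t^{-2/3}\Var h(t,0)$ has a finite positive limit. Since $tL^{-1/2}\le Ct^{2/3}$ in this range, (a) follows.

\emph{Proof of (a) for $t\ge3L^{3/2}$.} Now $t^{2/3}\le tL^{-1/2}$. Suppose first that $h_0$ is deterministic. Divide $[0,t]$ into $n=\lfloor t/(3L^{3/2})\rfloor$ equal intervals, with independent kernels $G_1,\dots,G_n$. The variable $X=\bar h(t,0)$ is increasing in each kernel, and multiplying one kernel by $e^\kappa$ adds $\kappa$ to $X$. Replacing $G_i$ by an independent copy $G_i'$ therefore changes $X$ by at most $\sup|\log G_i|+\sup|\log G_i'|$. The Efron--Stein inequality and Lemma \ref{mom} give $\Var X\le CnL$.

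By \eqref{B}, $\log G_i\le B\sqrt L$ everywhere with probability at least $0.9$. On the other hand, $\log G_i\ge(B+1)\sqrt L$ everywhere with probability at least $c$. To see this, cut the $i$-th interval into three parts, the first of length $L^{3/2}$. Use \eqref{B} on the outer parts, and Lemma \ref{corr} with $b=3B+1$ on the middle one. The values of $E[X\mid G_i]$ on these two events differ by at least $\sqrt L$. By orthogonality,
\[
\Var X\ge\sum_{i=1}^n\Var E[X\mid G_i]\ge cnL .
\]
Note that $nL$ is of order $tL^{-1/2}$. In equilibrium, the lower bound follows by conditioning on $h_0$. The upper bound follows because $X$ differs from its value for $h_0=0$ by at most $\sup|h_0|$, which is $O(\sqrt L)$ in $L^2(\Omega)$.

\emph{Proof of (c).} By the last observation, we may assume that $h_0$ is deterministic. Divide $[0,t]$ into $k=\lfloor n^{9/10}\rfloor$ equal intervals, with kernels $G^1,\dots,G^k$. The variables $Y_j=\log G^j(0,0)$ are independent and identically distributed. Since $M(r,t)\le M(r,s)+M(s,t)+\log L$, Lemma \ref{mom} gives $\|Y_j\|_3\le Cn^{1/10}\sqrt L$.

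By \eqref{CK}, $\osc\log G^j\le2(M'+M'')$, where $M'$ and $M''$ are the values of $M$ on the first and last subintervals of length $L^{3/2}$. The remainder $X-\sum_jY_j$ is given by the same formula as $X$, with the kernels $e^{-Y_j}G^j$. The Efron--Stein inequality shows that its variance is at most $CkL=o(nL)$. Hence $\Var\sum_jY_j\sim\Var X\ge cnL$. The Lyapunov ratio of $\sum_jY_j$ is $O(kn^{3/10}n^{-3/2})=o(1)$, and (c) follows.
\end{proof}

\section{Comparing Green's functions on the circle and on $\R$}\label{s6}

We now prove Theorem \ref{t4}. An upper bound for $F_L$ allows us to compare $F_L$ with fields on $\R$ at the next time scale. That comparison in turn restores the upper bound.

\begin{proof}[Proof of Theorem \ref{t4}]
Let $\Lambda=d^2/t^{4/3}$. We may assume that $\Lambda$ exceeds a large absolute constant, since otherwise \eqref{fail} is at least $1$ for a suitable $C$. The letter $J$ stands for any of the three intervals $I$, $[-L/2,L/2]$ and $[0,L]$.

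Write $t=2^n\tau_0$ with $\tau_0\in[2,4)$. Let $\eps=10^{-5}$, and for $0\le k\le n$ put
\[
\tau_k=2^k\tau_0,\qquad d_k=\sqrt{D\tau_k},\qquad\eps_k=\eps\,(\tau_k/t)^{1/6},\qquad\alpha_k=\eps_0+7\sum_{i<k}\eps_i,
\]
\[
\eta_k=(2^{k+1}-1)\,e^{-D/100},\qquad J_k=\Big\{x:\dist(x,J^c)\ge5d+\sum_{i<k}d_i\Big\}.
\]
Then $d_n=d$, $\sum_{i<n}d_i\le3d$ and $\alpha_k\le80\eps$. Since $D=\Lambda t^{1/3}$ and $\Lambda$ is large,
\begin{equation}\label{par}
\eps_kD=\eps\Lambda\,\tau_k^{1/3}(t/\tau_k)^{1/6}\ge1+\log\sqrt{2\pi\tau_k},\qquad\eta_k\le e^{-D/200},\qquad d_k\ge4 .
\end{equation}
An interval of \emph{level} $k$ is a time interval $[i\tau_k,(i+1)\tau_k]\subset[0,t]$ with $i\in\Z$. On such an interval we write $Q=(x-y)^2/\tau_k$, so that $Q\le D$ means $|x-y|\le d_k$. We will prove that on every interval of level $k$,
\begin{align}
&F_L(x,y)\le3\eps_kD+\alpha_kQ&&\text{for all }x,y,\tag{A$_k$}\\
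&|F_L(x,y)-F^J(x,y)|\le\eta_k&&\text{for }x\in J_k,\ |x-y|\le d_k.\tag{B$_k$}
\end{align}

\emph{Step 1: bounds on $\R$.} We require that, for every $k$ and on every interval of level $k$,
\begin{equation}\label{good}
|F^J(x,y)|\le\eps_k(D+Q)\qquad\text{whenever }x\in J\text{ or }y\in J .
\end{equation}
There are $m=t/\tau_k$ intervals of level $k$. Tile $\R^2$ by squares of side $\tau_k^{2/3}$. For each $i\ge0$, at most $CL\tau_k^{-2/3}$ of the relevant squares lie $i$ steps from the diagonal. On these squares,
\[
\eps_k(D+Q)\ge\eps\,\tau_k^{1/3}\big(\Lambda m^{1/6}+m^{-1/6}(i-1)_+^2\big).
\]
By Lemma \ref{box}, \eqref{good} fails with probability at most
\[
CLt^{-2/3}\sum_{m\ge1}m^2\exp(-c\Lambda m^{1/6})\le C\,(L/d)\,e^{-c\Lambda}.
\]

\emph{Step 2: level $0$.} At this level, $F_L\le\log U_L$ and $F^J\le\log U^J$. By Proposition \ref{p1}(a), the supremum of $F_L$ over each square has an exponential upper tail. The union bound of Step 1 and periodicity then give (A$_0$), outside an event of probability at most \eqref{fail}.

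Proposition \ref{p1}(b) applies with $\rho=3d$ to each unit square that meets $\{x\in J_0,\ |x-y|\le d_0\}$. Hence $|U_L-U^J|\le e^{-D/50}$ on this set, on all intervals of level $0$, except with probability
\[
CtLd\,\exp\big(-d^2/16+D/50\big).
\]
This is at most \eqref{fail}, because $t\le d^{3/2}$ and $\Lambda\le D\le d^2$. By \eqref{good}, $U^J\ge e^{-2\eps D}$ on the same set, and (B$_0$) follows.

\emph{Step 3: from level $k$ to level $k+1$.} This step is deterministic. Cut an interval of level $k+1$ into two halves, indexed by $1$ and $2$. With $z=(x+y)/2+w$, we have $Q_1+Q_2=Q+2w^2/\tau_k$. Thus \eqref{CK} becomes
\begin{equation}\label{CKF}
e^{F_L(x,y)}=\int_\R\exp\big(F_{L,1}(x,z)+F_{L,2}(z,y)-w^2/\tau_k\big)\,dw ,
\end{equation}
and the same formula holds for $F^J$.

Let $x\in J_{k+1}$ and $|x-y|\le d_{k+1}=\sqrt2\,d_k$. In particular, $x,y\in J$ and $Q\le D$. Split both integrals at $|w|=d_k/4$. In the inner part, $|z-x|\le d_k$, $|z-y|\le d_k$ and $z\in J_k$. By (B$_k$), the two inner integrals differ by a factor of at most $e^{2\eta_k}$. Restricting to $|w|\le1$ and using \eqref{good} and \eqref{par}, we see that both are at least $e^{-6\eps D}$.

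By (A$_k$) for $F_L$, and by \eqref{good} for $F^J$, both outer integrals are at most
\[
e^{86\eps D}\int_{|w|>d_k/4}e^{-(1-160\eps)w^2/\tau_k}\,dw\le e^{86\eps D-D/64}\sqrt{2\pi\tau_k}\le e^{87\eps D-D/64}.
\]
In both cases, the ratio of the outer to the inner integral is at most $e^{93\eps D-D/64}\le e^{-D/100}$. Therefore $|F_L-F^J|\le2\eta_k+e^{-D/100}=\eta_{k+1}$, which is (B$_{k+1}$).

We turn to (A$_{k+1}$). If $Q\ge D$, then \eqref{CKF}, (A$_k$) and \eqref{par} give
\[
F_L\le6\eps_kD+\alpha_kQ+\log\sqrt{2\pi\tau_k}\le(\alpha_k+7\eps_k)\,Q=\alpha_{k+1}Q .
\]
If $Q\le D$, we may assume by periodicity that $x\in[-L/4,3L/4]$. Since $L/4\ge8d$, we have $x\in J_{k+1}$ for $J=[-L/2,L/2]$ or for $J=[0,L]$. By (B$_{k+1}$) and \eqref{good},
\begin{equation}\label{two}
|F_L|\le2\eps_{k+1}D+1\le3\eps_{k+1}D .
\end{equation}
This completes the induction.

Part (b) of the theorem follows from (B$_n$) and \eqref{par}. The upper bound in (a) follows from (A$_n$). The lower bound follows from (B$_n$) and \eqref{good}, as in \eqref{two}.
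\end{proof}

\section{Appendix}\label{s7}

\noindent\emph{Two estimates on $\R$}

\begin{lemma}\label{box}
Let $t\ge2$, $\lambda\ge0$, and let $K\subset\R^2$ be a square of side $t^{2/3}$ with sides parallel to the axes. On the time interval $[0,t]$,
\[
P\Big(\sup_K|F|>\lambda t^{1/3}\Big)\le Ce^{-c\lambda}.
\]
For every $t>0$, the same bound holds for $\cL(0,x;t,y)+(x-y)^2/(2t)$.
\end{lemma}

\begin{proof}
By (F1), we may take $K=[0,\kappa]^2$ with $\kappa=t^{2/3}$. On this square, $|F-H|\le t^{1/3}$ and
\[
H(x,0)+H(0,y)-H(0,0)\le H(x,y)\le H(x,0)+H(\kappa,y)-H(\kappa,0).
\]
Each term on the left and on the right is controlled by (F2) and the symmetries in (F1). The bound for $\cL$ follows from (F3).
\end{proof}

\begin{lemma}\label{cross}
For every $R>0$, there is $a\in(0,1)$ such that for large $t$, with probability at least $0.9$,
\[
|H(x,y)-H(x,0)-H(0,y)+H(0,0)|\le t^{-2}\qquad\text{for all }|x|\le Rt^{2/3},\ |y|\le at^{2/3}.
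\]
\end{lemma}

\begin{proof}
Put $X=Rt^{2/3}$, $Y=at^{2/3}$ and $\psi(x)=H(x,Y)-H(x,-Y)$. By (F1), $\psi$ is nondecreasing and the quantity to be bounded is at most $\psi(X)-\psi(-X)$.

We use (F4) with $\theta=\Theta t^{-1/3}$. Let $\nu_\pm$ be the probability measures with densities proportional to $\exp(f_\pm(x)+H(x,\mp Y))$. Then $\exp(\pm[g_\pm(Y)-g_\pm(-Y)])=\int e^{\pm\psi}d\nu_\pm$. With $g=g_+-g_-$, the monotonicity of $\psi$ gives
\begin{equation}\label{sand}
\psi(X)-\psi(-X)\le g(Y)-g(-Y)-\log\nu_+([X,\infty))-\log\nu_-((-\infty,-X]).
\end{equation}

Write $x=t^{2/3}v$. By Lemma \ref{box} and Brownian scaling, there is $C$, independent of $a$ and $\Theta$, such that with probability at least $0.99$,
\[
\Big|t^{-1/3}\big(f_+(x)+H(x,-Y)\big)-\Theta v+\tfrac12(v+a)^2\Big|\le C+|v|\qquad\text{for all }v .
\]
The rescaled exponent is then at most $\Theta R+C'-v^2/4$ for $v\le R$, and at least $\Theta(R+1)-C_R$ for $v\in[R+1,R+2]$. We fix $\Theta$ so large that this implies $\nu_+((-\infty,X))\le e^{-t^{1/3}}$. The measure $\nu_-$ is treated symmetrically.

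By (F4) and Brownian scaling, $g(Y)-g(-Y)$ has the same law as
\[
\log\bigg(1+\frac{\int_{-a}^a\exp(t^{1/3}\beta(v))\,dv}{\int_{-\infty}^{-a}\exp(t^{1/3}\beta(v))\,dv}\bigg),
\]
where $\beta$ is a two-sided Brownian motion with variance parameter $2$ and drift $2\Theta$. For small $a$, we have $\max_{[-a,a]}\beta<\max_{[-1,-a]}\beta$ with probability at least $0.99$. On this event, the last display tends to $0$ exponentially fast in $t^{1/3}$. The lemma now follows from \eqref{sand}.
\end{proof}

\noindent\emph{A Gronwall-type lemma}

\begin{lemma}\label{gron}
Let $T\le4$ and $c_1,c_2\ge0$. Let $f:(0,T]\to\R_+$ be bounded and Borel, and suppose that
\[
f(t)\le c_1+c_2\int_0^t\Big(\frac{s(t-s)}t\Big)^{-1/2}f(s)\,ds,\qquad0<t\le T .
\]
Then $f\le Cc_1$, where $C$ depends only on $c_2$.
\end{lemma}

\begin{proof}
The kernel is bounded in $L^{3/2}(0,t)$, uniformly in $t\le4$. By H\"older's inequality, $f(t)^3\le4c_1^3+C\int_0^tf(s)^3ds$. The classical Gronwall lemma applies to $f^3$.
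\end{proof}

\end{document}
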